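\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gap}{\operatorname{gap}}

\title[Compaction and relaxation in the parking-lot model]{Logarithmic compaction and the sharp relaxation rate for the parking-lot model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider unit cars that park at random on a line and leave at rate one. When vacancies are refilled immediately, we prove that the uncovered fraction at time $t$ is asymptotic to $1/\log t$, as predicted in 1994. When the parking rate is a large number $\lambda$, we prove that the spectral gap on the whole line is asymptotic to $2(\log\lambda)^3/\lambda$, the rate predicted by Talbot, Tarjus and Viot. The partition function of the model solves the linear delay equation that governs persistence in a delayed chemostat, and we make use of the way in which quotients of its solutions forget their history.
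\end{abstract}

\maketitle

\section{Introduction}

The parking-lot model describes reversible adsorption on a line. Cars of length one try to park at rate $\lambda$ per unit length, and an attempt succeeds if it overlaps no parked car. Each parked car leaves at rate one. Without departures the line jams at R\'enyi's coverage $0.7475\ldots$ \cite{R}. With departures the coverage keeps growing, but very slowly, because many cars must move to make room for one more. For this reason the model is a standard explanation \cite{BKNJN} of the inverse-logarithmic compaction observed in tapped granular materials \cite{Kn}.

This article concerns two predictions for the model. The first is due to Krapivsky and Ben-Naim \cite{KB} and to Jin, Tarjus and Talbot \cite{JTT}. They considered immediate adsorption, $\lambda=\infty$, and found from heuristic arguments and simulations that the coverage satisfies
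\begin{equation}\label{pred1}
1-\rho(t)\sim\frac1{\log t}.
\end{equation}
The second concerns the final approach to equilibrium for large finite $\lambda$. Mean-field theory gives the rate $(\log\lambda)^2$, but simulations show a far slower decay \cite{KNT,TTV}. From an approximate treatment of the gap distribution, Talbot, Tarjus and Viot \cite{TTV} obtained the rate that in our units reads
\begin{equation}\label{pred2}
\Gamma=\frac{2(\log\lambda)^3}{\lambda}.
\end{equation}

We know of no proof of either prediction. For finite $\lambda$ the model is the Glauber dynamics of a gas of hard rods. Its spectral gap is known to be positive at small activity \cite{KL,BCDP} and under mixing conditions \cite{BCC}, and there is recent progress for spheres in every dimension \cite{KVZ,GJ}. These results do not give the behaviour of the gap as $\lambda\to\infty$, and they do not apply to $\lambda=\infty$, where the process is irreversible. Theorems \ref{compaction} and \ref{relaxation} establish \eqref{pred1} and \eqref{pred2}, constants included.

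Our starting point is an idea of Rodriguez Cartabia \cite{RC}. To decide persistence in a delayed chemostat, he takes a positive solution $c$ of a linear delay equation and forms a quotient $\varphi$ of two of its values one delay apart. He shows that $\varphi$ forgets the history of $c$, so that an unknown history can be replaced by a convenient one. The partition function of the parking lot solves that same equation, with position in place of time and the length of a car as the delay. Here $\varphi$ is the probability that a gap can hold a car, and forgetting the history means forgetting the boundary condition.

Section \ref{main} contains the definitions and the two theorems. Section \ref{cases} applies them to the situations studied in the physics literature. The theorems are proved in Section \ref{proofs}, and the statements of Section \ref{cases} in Section \ref{remaining}.

\section{Main results}\label{main}

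A configuration $\omega$ is a family of unit intervals with disjoint interiors, which we identify with their left endpoints. Let $S_n$ be the set of configurations $x_1<\dots<x_n$ in $[0,L]$. Such a configuration has \emph{gaps} $g_0,\dots,g_n\ge0$, including the two at the walls, and they add up to $L-n$. Thus $S_n$ is a simplex of volume $(L-n)^n/n!$. Car $i$ can move in a range of length $s_i=g_{i-1}+g_i$. We denote by $P_i(\omega,d\omega')$ the kernel that relocates it uniformly in this range. This kernel is symmetric with respect to Lebesgue measure.

For $\lambda>0$ the partition function is
\begin{equation}\label{c}
c(L)=\sum_{0\le n\le L}\frac{\lambda^n(L-n)^n}{n!}.
\end{equation}
It equals $1$ on $[0,1]$ and solves $c'(x)=\lambda c(x-1)$ for $x>1$. As in \cite{RC}, the quotient $\varphi(x)=c(x)/c(x+1)$ satisfies
$$\varphi(x)=e^{-\lambda\int_{x-1}^x\varphi(r)\,dr},\qquad x\ge1.$$
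The constant solution of this equation is $e^{-\theta}$, where $\theta>0$ is defined by
\begin{equation}\label{theta}
\theta e^{\theta}=\lambda .
\end{equation}
Note that $\theta\sim\log\lambda$ as $\lambda\to\infty$.

\subsection{The compaction law}

A configuration is \emph{jammed} if all its gaps are shorter than $1$. The process with \emph{immediate adsorption} moves on jammed configurations as follows. At rate one, each car $i$ is relocated according to $P_i$. If this opens a gap of length at least $1$, a new car is placed uniformly in that gap. Since $s_i<2$, the result is again jammed.

Let $L\rho_L(t)$ be the expected number of cars at time $t$. The functions $\rho_L$ are non-decreasing, so every sequence $L\to\infty$ has a subsequence along which they converge pointwise. We call any such limit $\rho$ a \emph{limiting coverage}. Some condition on the initial state is needed, since a close-packed line cannot be compacted.

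\begin{defi}[Regular initial laws]
A family of laws on the jammed configurations of $[0,L]$, $L\ge2$, is \emph{regular} if they have Lebesgue densities $j_0$ with $\int j_0\log j_0\le KL$ for some constant $K$.
\end{defi}

\begin{thm}[Compaction law]\label{compaction}
For regular initial laws there is a constant $C=C(K)$ such that
\begin{equation}\label{upper}
1-\rho_L(t)\le\frac1{\log t}+C\,\frac{\log\log t}{(\log t)^2}
\end{equation}
whenever $t\ge C$ and $L\ge(\log t)^4$. Moreover, every limiting coverage satisfies
$$\lim_{t\to\infty}\,(1-\rho(t))\log t=1 .$$
\end{thm}

\subsection{The relaxation rate}

Now let $\lambda$ be finite. In $[0,L]$ the model is reversible for the law $\mu_L$ with density $\lambda^n/c(L)$ on $S_n$. On the line the equilibrium $\mu$ is the stationary renewal process whose gaps are independent and exponential with mean $1/\theta$. By \eqref{theta}, if we condition $\mu$ on the cars that are not contained in a given interval, the remaining cars have a law $\mu_L$ in the part of the interval left free. For each of these measures the Dirichlet form is
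$$\E(f)=\mathbb{E}\sum_{x\in\omega}\big(f(\omega)-f(\omega\setminus x)\big)^2 .$$

\begin{defi}[Spectral gap]
A function is \emph{local} if it is bounded, measurable, and depends only on the cars meeting some bounded interval. We denote by $\gap(\lambda)$ the infimum of $\E(f)/\Var f$ under $\mu$, over local $f$ of positive variance.
\end{defi}

\begin{thm}[Relaxation rate]\label{relaxation}
As $\lambda\to\infty$,
$$\gap(\lambda)=\big(2+O(\theta^{-1/4})\big)\,\theta^2e^{-\theta}\sim\frac{2(\log\lambda)^3}{\lambda}.$$
\end{thm}

\section{Particular cases and previous results}\label{cases}

\subsection{An initially empty line}

With immediate adsorption, an empty segment is filled at time zero by R\'enyi's procedure: cars are placed one after another, uniformly among the available positions, until the segment is jammed.

\begin{prop}\label{renyi}
The laws produced by R\'enyi's procedure are regular, with $K=4$.
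\end{prop}

Hence Theorem \ref{compaction} gives \eqref{pred1} in the setting of \cite{JTT,KB}. The uncovered fraction under $\mu$ is $1/(1+\theta)$. So, to first order, the uncovered fraction at time $t$ is that of the equilibrium with $\lambda=t$.

\subsection{Fluctuations of the density}

Let $N_L$ be the number of cars with left endpoint in $[0,L]$. Under $\mu$ the ratio $\E(N_L)/\Var N_L$ tends to $(1+\theta)^2$ as $L\to\infty$. This is the mean-field rate. It is too large because it counts departures that are undone almost at once.

Consider the stationary dynamics on the line, that is, the reversible process associated with the closure of $\E$ (see \cite{KL}). Let $R_L(t)$ be the correlation coefficient of the values of $N_L$ at times $0$ and $t$. The next statement shows that \eqref{pred2} is the rate at which the density itself relaxes.

\begin{cor}\label{correlation}
With $\Gamma$ as in \eqref{pred2},
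$$\lim_{\lambda\to\infty}\ \limsup_{L\to\infty}\ \sup_{t\ge0}\big|R_L(t)-e^{-\Gamma t}\big|=0 .$$
\end{cor}

\begin{rem}
We do not determine the second term in the expansion of $1-\rho(t)$. Nor do we treat the crossover, for finite $\lambda$ and an empty start, from the logarithmic regime to the exponential one.
\end{rem}

\section{Proof of the main results}\label{proofs}

In this section $C$ and the constants in $O(\cdot)$ are absolute, except that in the proof of Theorem \ref{compaction} they may depend on $K$. We write $\Var_if$ for the variance of $f$ under $P_i(\omega,\cdot)$. A gap of length at least $1$ is called \emph{long}.

\subsection{Main ideas of the proofs}

The heuristic picture, which goes back to \cite{KB,KNT,TTV}, has two time scales. Relocations redistribute neighbouring gaps, as energy is redistributed in the model of \cite{KMP}, and they reach local equilibrium quickly. A car is gained only when a relocation opens a long gap. If the mean gap is $1/\theta$, this happens at a rate close to $2\varphi=2e^{-\theta}$ per car. Solving $(1/\theta)'=-2e^{-\theta}$ suggests $\theta\sim\log t$. Dividing the rate by $\theta^{-2}$, the variance of the number of cars per unit length, suggests Theorem \ref{relaxation}.

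For Theorem \ref{compaction} we follow the entropy relative to an equilibrium whose parameter $\theta$ grows like $\log t$, in the spirit of Yau \cite{Y}. The dissipation of this entropy forces local equilibrium, which gives \eqref{upper}. Its positivity prevents the coverage from running ahead of the moving equilibrium, which gives the opposite bound.

For Theorem \ref{relaxation} we separate the two time scales on segments of length about $\theta^6$. We then pass to the whole line by forgetting boundary conditions, through the two-block recursion used in \cite{BCC}. The contraction factor per delay in \cite[Lemma 4.5]{RC} would here be $1-e^{-\lambda}$, which is too close to $1$ for segments of this size. We keep the plan of that lemma, a zero in each delay interval followed by a contraction, but we contract an energy.

\subsection{Preliminary results}

\begin{lem}\label{forget}
Let $\theta\ge1$ and $\varepsilon(x)=(1+\theta)e^{-\theta x}c(x)-1$. Then $c(x)\le e^{\theta x}$ for $x\ge0$, and
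$$|\varepsilon(x)|\le2\theta^{3/2}e^{-x/(6\theta^2)}\qquad\text{for }x\ge1 .$$
In particular $\varphi(x)=e^{-\theta}(1+\varepsilon(x))/(1+\varepsilon(x+1))$ tends to $e^{-\theta}$.
\end{lem}

\begin{proof}
The function $y(x)=e^{-\theta x}c(x)$ solves $y'(x)=\theta(y(x-1)-y(x))$ for $x>1$. So $y(x)+\theta\int_{x-1}^xy$ is constant, and its value at $x=1$ is $1$. This gives $0<y\le1$ and $|\varepsilon|\le\theta$. It also gives $\varepsilon(x)+\theta\int_{x-1}^x\varepsilon=0$, so $\varepsilon$ has a zero in $[x-1,x]$ for each $x\ge1$.

Put $V(x)=\varepsilon(x)^2+\theta\int_{x-1}^x\varepsilon^2$. Since $\varepsilon$ solves the same equation as $y$,
$$V'(x)=-\theta\big(\varepsilon(x)-\varepsilon(x-1)\big)^2=-\varepsilon'(x)^2/\theta .$$
Because of the zero, for $x\ge2$ we have
$$V(x)\le2\theta\max_{[x-1,x]}\varepsilon^2\le2\theta\int_{x-1}^x\varepsilon'^2=2\theta^2\big(V(x-1)-V(x)\big).$$
Hence $V(x)\le e^{-1/(3\theta^2)}V(x-1)$. As $V\le2\theta^3$ on $[1,2]$, we conclude that $\varepsilon(x)^2\le V(x)\le4\theta^3e^{-x/(3\theta^2)}$.
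\end{proof}

A \emph{window} $W$ is a set of $m$ consecutive gaps in $S_n$. We write $G_W$ for their sum, and $i\in W$ if both gaps adjacent to car $i$ belong to $W$. Given the other gaps, those in $W$ are uniform on a simplex. Let $\Var_W$ denote the corresponding conditional variance. Caputo, Labb\'e and Lacoin \cite{CLL} proved that, for $m\ge2$ gaps, the dynamics with generator $\sum_{i\in W}(P_i-1)$ has spectral gap $1-\cos(\pi/m)$. This is at least $2/m^2$, so
\begin{equation}\label{CLL}
\int\Var_Wf\le\frac{m^2}2\sum_{i\in W}\int\Var_if .
\end{equation}

\begin{lem}\label{window}
Let $m\ge3$, and let $B$ be an event with conditional probability $q$ given the gaps outside $W$. Then
\begin{equation}\label{trace}
\int_Bf^2\le2\int\Var_Wf+2\int qf^2 .
\end{equation}
If $f=0$ on $B$, then $\int qf^2\le\int\Var_Wf$. Moreover, with $x=(1-1/G_W)_+$, a given gap of $W$ is long with conditional probability $p(G_W)=x^{m-1}$, and for $i\in W$ the conditional probability of $\{s_i>1\}$ is at most $mx^{m-2}$.
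\end{lem}

\begin{proof}
Let $\bar f$ be the conditional mean of $f$. For \eqref{trace}, use $f^2\le2(f-\bar f)^2+2\bar f^2$ and Jensen's inequality. If $f=0$ on $B$, then $\bar f^2\le(1-q)\overline{f^2}$ by Cauchy--Schwarz, which gives the second claim. The last two probabilities are tails of beta distributions, equal to $x^{m-1}$ and $x^{m-1}+(m-1)(1-x)x^{m-2}$.
\end{proof}

The next two lemmas concern immediate adsorption. Let $j=j_t$ be the density at time $t$, extended by zero to configurations that are not jammed. Summing over all the $S_n$, we set
$$h=\int j\log j,\qquad \I=\int\sum_i\Var_i\sqrt j,\qquad Q=\int j\,\#\{i:s_i>1\}.$$
Let $J=L\rho_L'$ be the rate at which cars are gained. Each of $\I$, $Q$, $J$ is at most $L$.

\begin{lem}\label{entropy}
Let $z\ge e$ and $A>0$ be continuous functions of time. If $h(t_1)<\infty$ and $t_2>t_1$, then
$$h(t_2)-h(t_1)\le\int_{t_1}^{t_2}\Big(J\log z-\I+\frac{2LA}{z}+\frac{2Q}{A}\Big)\,dt .$$
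\end{lem}

\begin{proof}
Let $\psi$ be the logarithm truncated to $[-M,M]$, and let $\beta(x)=\int_0^x\psi$. The jump rates are bounded, so $j_t$ is continuously differentiable in $L^1$. The derivative of $\int\beta(j_t)$ is the integral of $\psi(j(\omega'))-\psi(j(\omega))$ against the flux of jumps $\omega\to\omega'$. We treat the two kinds of jumps separately.

\emph{Step 1.} By symmetry of $P_i$, the jumps that add no car contribute
$$-\frac12\sum_i\iint\big(j(\omega)-j(\omega')\big)\big(\psi(j(\omega))-\psi(j(\omega'))\big)P_i(\omega,d\omega')\,d\omega ,$$
where both $\omega$ and $\omega'$ are jammed. As $M\to\infty$ this decreases to a limit that is at most $-2D$. Here $D$ is the sum of the same integrals with integrand $(\sqrt{j(\omega)}-\sqrt{j(\omega')})^2$, and we have used $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. Since $j$ vanishes off the jammed set, $\I=D/2+J$.

\emph{Step 2.} In a jump that adds a car, car $i$ moves to a position $y_1$ and opens a gap of length $1+s'$, in which a car is placed at $y_2$. The flux $\Phi$ of these jumps has mass $J$, and it has density $j(\omega)/(s_is')$ in the variables $(\omega,y_1,y_2)$. We claim that
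\begin{equation}\label{pointwise}
\psi(j(\omega'))-\psi(j(\omega))\le\log z-1+\frac{As'j(\omega')}{z\,j(\omega)}+\log_+\frac1{As'} .
\end{equation}
If $j(\omega')<j(\omega)$, this follows from $z\ge e$. Otherwise the left side is at most $\log(j(\omega')/j(\omega))$, and we apply $\log x\le x-1$ to the third term on the right.

To integrate that term, describe the jump by $\omega'$, by the two neighbouring cars of $\omega'$ that are $y_1$ and $y_2$, and by the old position $x_i$. There are at most $2L$ choices for the ordered pair of cars. Since $\omega$ is jammed, $x_i$ ranges over a set of length $2-s_i<1$. As $s_i>1$, the integral against $\Phi$ is at most $2LA/z$.

Given $\omega$ and $i$ with $s_i>1$, the variable $s'$ has density $2/s_i\le2$ on $(0,s_i-1)$. So the last term of \eqref{pointwise} has integral at most $2Q\int_0^\infty\log_+(1/(Ax))\,dx=2Q/A$.

Now integrate in time and let $M\to\infty$. Then $\int\beta(j)\to h-1$, and the lemma follows from $2D+J\ge\I$.
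\end{proof}

\begin{lem}\label{local}
Let $m\ge3$ be an integer, $L\ge2m$ and $b>0$. At all times,
\begin{align}
Q&\le6m^5\I+8Lm^22^{-m},\label{Q}\\
1-\rho_L&\le\frac1b+\frac1m+\frac{m^3e^b\,\I}{L}+\frac{2m}L.\label{vac}
\end{align}
\end{lem}

\begin{proof}
A jammed configuration has more than $L/2$ gaps. We sum over all windows of $m$ gaps. There are at most $L$ of them, and each car belongs to at least one and at most $m$. The function $\sqrt j$ vanishes when the first gap of $W$ is long. So Lemma \ref{window} and \eqref{CLL} give
\begin{equation}\label{X}
\int\sum_Wp(G_W)\,j\le\int\sum_W\Var_W\sqrt j\le m^3\I .
\end{equation}
Separating the cases $x\ge1/2$ and $x<1/2$, we have $mx^{m-2}\le2mp(G_W)+m2^{2-m}$. Apply \eqref{trace} with $f=\sqrt j$ and $B=\{s_i>1\}$, and sum over $W$ and $i\in W$. Together with \eqref{X} this yields \eqref{Q}.

All but $2m$ gaps lie in exactly $m$ windows, so a jammed configuration satisfies $L-n\le2m+\frac1m\sum_WG_W$. Put $G^+=1+m/b$, so that $p(G^+)=(1+b/m)^{1-m}\ge e^{-b}$. Since $p$ is non-decreasing and $G_W<m$, we have $G_W\le G^++me^bp(G_W)$. Taking expectations and using \eqref{X} gives \eqref{vac}.
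\end{proof}

We turn to finite $\lambda$. The following inequality is a discrete Bochner estimate of the kind used in \cite{BCDP}.

\begin{lem}\label{bochner}
Let $w_0,\dots,w_k$ and $\kappa$ be positive, with $w_{n-1}w_{n+1}\le e^{-\kappa}w_n^2$ for $0<n<k$. If $\sum w_nF_n=0$, then
$$\sum_{n\le k}w_nF_n^2\le\Big(1+\frac1\kappa\Big)\sum_{n<k}w_{n+1}(F_{n+1}-F_n)^2 .$$
\end{lem}

\begin{proof}
Put $d_0=0$, $d_n=w_{n-1}/w_n$ and $U_n=-w_n^{-1}\sum_{i\le n}w_iF_i$. Then $U_{-1}=U_k=0$ and $F_n=d_nU_{n-1}-U_n$. Summation by parts gives
$$\sum w_nF_n^2=\sum_{n<k}w_nU_n(F_{n+1}-F_n).$$
Expanding the square instead, and using $2U_{n-1}U_n\le U_{n-1}^2+U_n^2$, we get
$$\sum w_nF_n^2\ge\sum_{n<k}w_n(d_{n+1}-d_n)U_n^2\ge(1-e^{-\kappa})\sum_{n<k}w_nd_{n+1}U_n^2 .$$
Apply Cauchy--Schwarz to the first identity, and note that $w_n/d_{n+1}=w_{n+1}$ and $(1-e^{-\kappa})^{-1}\le1+1/\kappa$.
\end{proof}

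Let $\tau(L)$ be the smallest constant such that $\Var f\le\tau(L)\E(f)$ under $\mu_L$ for all bounded $f$. The next lemma produces the constant $2$ in Theorem \ref{relaxation}.

\begin{lem}\label{block}
If $\lambda$ is large and $\theta^6\le L\le4\theta^6$, then
$$\tau(L)\le\big(1+O(\theta^{-1/4})\big)\frac{\lambda}{2\theta^3}.$$
\end{lem}

\begin{proof}
We use the unnormalized measure $\nu=c(L)\mu_L$. Let $w_n=\nu(S_n)$, let $F_n$ be the mean of $f$ on $S_n$, and put $\Delta_n=F_{n+1}-F_n$. Let $\E_n$ be the contribution of $S_n$ to the Dirichlet form under $\nu$, and $\E_*=\sum\E_n$. The measure $\lambda\,\nu(d\omega)\,dy$ on pairs with $\omega\in S_n$ and $\omega\cup y\in S_{n+1}$ projects to $(n+1)\nu$ on $S_{n+1}$, and
$$\E_{n+1}=\iint\big(f(\omega\cup y)-f(\omega)\big)^2\lambda\,\nu(d\omega)\,dy .$$
Since $f(\omega\setminus x_i)$ does not depend on $x_i$, and by \eqref{CLL},
\begin{equation}\label{level}
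\sum_i\int_{S_n}\Var_if\,d\nu\le\E_n,\qquad\int_{S_n}(f-F_n)^2d\nu\le L^2\E_n .
\end{equation}
For $n+1<L$ write $a_n=L-n-1$ and $\theta_n=(n+1)/a_n$. Put $\eta=\theta^{-1/2}$, and let $n_*$ be the first $n$ with $\theta_n\ge(1-\eta)\theta$. For $n\ge n_*$ we have $a_n\le(1+O(\eta))L/\theta$ and $n=(1-O(1/\theta))L$.

\emph{Step 1: a rough bound for every $n$.} Write
$$\Delta_n=[F_{n+1}-f(\omega\cup y)]+[f(\omega\cup y)-f(\omega)]+[f(\omega)-F_n],$$
square, and integrate against $\lambda\,\nu(d\omega)\,dy$. For fixed $\omega$, the position $y$ ranges over a set of length at most $a_n$. By \eqref{level},
\begin{equation}\label{rough}
w_{n+1}\Delta_n^2\le6L^2(1+\lambda a_n)(\E_n+\E_{n+1}).
\end{equation}

\emph{Step 2: a sharp bound when $n\ge n_*$ and $a_n\ge\lambda^{-1/4}$.} Let $m=40$. For each car $i$ choose a window $W_i$ of $m$ gaps with $i\in W_i$, and define
$$A_i=\big\{G_{W_i}\le1+\eta,\ \max(g_{i-1},g_i)\ge1+\lambda^{-1/2}\big\},\qquad B_i=\{G_{W_i}\le1+\eta,\ s_i>1\}.$$
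Relocating car $i$ changes neither $s_i$ nor $G_{W_i}$, and it opens a long gap with probability $2(s_i-1)/s_i$ when $1<s_i<2$. Hence
\begin{equation}\label{enter}
P_i(\omega,A_i)\le2\eta\,\mathbf 1_{B_i}(\omega).
\end{equation}
Let $M$ be the measure on quadruples $(i,\omega,\omega',y)$ in which $(\omega,\omega')$ has the weight $\nu(d\omega)P_i(\omega,d\omega')$, restricted to $\omega\notin A_i$ and $\omega'\in A_i$, and $y$ is a uniform position for a new car in the long gap of $\omega'$ adjacent to car $i$.

We first compute its mass $|M|$. By symmetry of $P_i$ and \eqref{enter}, we have $|M|\ge(1-2\eta)\sum_i\nu(A_i)$. Subtract $1+\lambda^{-1/2}$ from the long gap, and put $a'=a_n-\lambda^{-1/2}$. This shows that $\nu(A_i)$ equals $2(\lambda a')^n/n!$ times the probability that $m$ given gaps, out of $n+1$ uniform gaps with sum $a'$, add up to at most $\eta-\lambda^{-1/2}$. The mean of this sum is at most $m/\theta_n=O(\eta^2)$, so the probability is $1-O(\eta)$ by Markov's inequality. Also $(a'/a_n)^n\ge1-L\lambda^{-1/4}$ and $(\lambda a_n)^n/n!=w_{n+1}\theta_n/\lambda$. Thus
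\begin{equation}\label{mass}
|M|\ge(1-O(\eta))\,\frac{2L\theta}{\lambda}\,w_{n+1}.
\end{equation}

Now write $\Delta_n=T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=F_{n+1}-f(\omega'\cup y),& T_2&=f(\omega'\cup y)-f(\omega'),\\
T_3&=f(\omega')-f(\omega),& T_4&=f(\omega)-F_n .
\end{align*}
A gap is adjacent to at most two cars, and $y$ has density at most $\lambda^{1/2}$. So the marginal of $(\omega',y)$ is at most $2\lambda^{1/2}\nu(d\omega')\,dy$, and
$$\int(T_1^2+T_2^2)\,dM\le CL^3\lambda^{-1/2}\E_{n+1}.$$
For each $i$, the measure $M$ charges at most one of the two orders of a pair $\{\omega,\omega'\}$. Hence
$$\int T_3^2\,dM\le\sum_i\int_{S_n}\Var_if\,d\nu\le\E_n .$$
By Lemma \ref{window}, the conditional probability of $B_i$ in $W_i$ is at most $m\eta^{m-2}$. Each car belongs to at most $2m$ of the windows $W_i$. Therefore \eqref{enter}, \eqref{trace}, \eqref{CLL} and \eqref{level} give
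$$\int T_4^2\,dM\le2\eta\sum_i\int_{B_i}(f-F_n)^2d\nu\le4\eta\big(m^3+m\eta^{m-2}L^3\big)\E_n\le C\eta\,\E_n ,$$
because $\eta^{38}L^3\le64/\theta$. The triangle inequality in $L^2(M)$ and \eqref{mass} now yield
\begin{equation}\label{sharp}
w_{n+1}\Delta_n^2\le\frac{\lambda}{2L\theta}\Big(\E_n+C\sqrt\eta\,(\E_n+\E_{n+1})\Big).
\end{equation}

\emph{Step 3: the levels $n\ge n_*$.} We have $\log w_n=n\log\lambda+n\log(L-n)-\log n!$. The last term is concave. The second derivative of $x\log(L-x)$ is at most $-x/(L-x)^2$. So Lemma \ref{bochner} applies to the weights $(w_n)_{n\ge n_*}$ with
$$\kappa=\frac{n_*}{(a_{n_*}+1)^2}\ge(1-O(\eta))\frac{\theta^2}{L}.$$
Let $F^*$ be the weighted mean of $(F_n)_{n\ge n_*}$. At most one index has $a_n<\lambda^{-1/4}$. We use \eqref{rough} for that index and \eqref{sharp} for the others, and obtain
\begin{equation}\label{cold}
Y:=\sum_{n\ge n_*}w_n(F_n-F^*)^2\le\Big(\big(1+C\sqrt\eta\big)\frac{\lambda}{2\theta^3}+CL^3\lambda^{3/4}\Big)\E_* .
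\end{equation}

\emph{Step 4: the levels $n<n_*$.} Here $\theta_n<(1-\eta)\theta$, so
$$\frac{w_{n+1}}{w_n}=\frac{\lambda}{\theta_n}\Big(1+\frac1{a_n}\Big)^{-n}\ge\frac{\lambda e^{-\theta_n}}{\theta_n}\ge e^{\sqrt\theta}.$$
Thus $\sum_{n\le k}w_n\le2e^{-\sqrt\theta}w_{k+1}$ for $k<n_*$. Also
$$(F_n-F^*)^2\le2(F_{n_*}-F^*)^2+2L\sum_{n\le k<n_*}\Delta_k^2 .$$
With \eqref{rough}, these two facts give
$$\sum_{n<n_*}w_n(F_n-F^*)^2\le Ce^{-\sqrt\theta}\big(Y+L^4\lambda\,\E_*\big).$$

Add this bound, \eqref{cold}, and the second inequality of \eqref{level} summed over $n$. Since $L\le4\theta^6$, we get $\int(f-F^*)^2d\nu\le(1+O(\sqrt\eta))\lambda\,\E_*/(2\theta^3)$, which proves the lemma.
\end{proof}

The last lemma uses the forgetting property to remove the upper bound on $L$.

\begin{lem}\label{long}
The conclusion of Lemma \ref{block} holds uniformly for all $L\ge\theta^6$.
\end{lem}

\begin{proof}
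Let $L>4\theta^6$, and let $[a,b]\subset[L/3,2L/3]$ have length $\sqrt L$. Let $X$ be the set of cars with left endpoint smaller than $a$, and $Y$ the set of cars with right endpoint larger than $b$. The other cars lie in an interval $[x,y]$, where $x\in[a,a+1]$ depends only on $X$ and $y\in[b-1,b]$ depends only on $Y$. The joint density of $(X,Y)$ is proportional to
$$\lambda^{|X|+|Y|}\,c(y-x)=\frac{\lambda^{|X|}e^{-\theta x}\cdot\lambda^{|Y|}e^{\theta y}}{1+\theta}\,\big(1+\varepsilon(y-x)\big).$$
Since $\theta^2\le L^{1/3}$, Lemma \ref{forget} gives $|\varepsilon(y-x)|\le C/\sqrt L$. So the density of $(X,Y)$ with respect to the product of its marginals differs from $1$ by at most $\delta=C/\sqrt L$.

Let $f$ have mean zero, and let $f_X$ and $f_Y$ be its conditional expectations given $X$ and given $Y$. In $L^2(\mu_L)$ we have $|\langle f_X,f_Y\rangle|\le\delta\|f_X\|\|f_Y\|$, and therefore
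$$\|f_X\|^2+\|f_Y\|^2=\langle f,f_X+f_Y\rangle\le\|f\|\sqrt{(1+\delta)\big(\|f_X\|^2+\|f_Y\|^2\big)} .$$
It follows that
$$(1-\delta)\Var f\le\mathbb{E}\Var(f\mid X)+\mathbb{E}\Var(f\mid Y).$$
Given $X$, or given $Y$, the remaining cars have a law $\mu_{L'}$ with $L/3\le L'\le2L/3$. So the right side is at most $\sup\tau(L')$ times the Dirichlet form in which the cars contained in $[a,b]$ are counted twice. Averaging over $\lfloor\sqrt L/3\rfloor$ non-overlapping choices of $[a,b]$, we find
$$\tau(L)\le\Big(1+\frac C{\sqrt L}\Big)\sup_{L/3\le L'\le2L/3}\tau(L').$$
Iterate until the length falls in $[\theta^6,4\theta^6]$. The lengths decrease geometrically, so the product of the factors is $1+O(\theta^{-3})$.
\end{proof}

\subsection{Proof of Theorem \ref{compaction}}

Write $v=1-\rho_L$ and $u=\log t$. In this proof the equilibrium parameters depend on time:
$$\theta=u+12\log u,\qquad z=\theta e^\theta,\qquad H(t)=h(t)-L\rho_L(t)\log z+L\theta .$$
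By Jensen's inequality and Lemma \ref{forget}, with $c$ formed for $\lambda=z$,
$$H(t)\ge L\theta-\log c(L)\ge0 .$$
Fix a large absolute constant $t_0=e^{u_0}$. Lemma \ref{entropy} with the constant functions $e$ and $1$ in place of $z$ and $A$ gives $h(t_0)\le KL+4Lt_0$. So $H(t_0)\le CL$.

For $t\ge t_0$ we use Lemma \ref{entropy} with the above $z$ and with $A=u^{11}$. Since $z\ge tu^{13}$, we have $2A/z\le2/(tu^2)$. If $L\ge u^4$ and $t_0$ is large enough, \eqref{Q} with $m=\lceil u^2\rceil$ gives
$$\frac{2Q}A\le\frac\I2+\frac{L}{tu^2}.$$
Note that $1/(tu^2)$ is integrable at infinity. The term $J\log z$ cancels against the derivative of $L\rho_L\log z$, and $(\log z)'=\theta'(1+1/\theta)$. Changing to the variable $r=\log t$ in the remaining term, we obtain for $t\ge t_0$ and $L\ge u^4$
\begin{equation}\label{balance}
\frac1{2L}\int_{t_0}^t\I\le C+\int_{u_0}^{u}\Big(1+\frac{12}r\Big)\Big(v(e^r)-\frac{1-v(e^r)}{r+12\log r}\Big)\,dr .
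\end{equation}

\begin{proof}[Proof of the upper bound]
The right side of \eqref{balance} is at most $Cu$. Hence, for $t\ge2t_0$, there is $t'\in[t/2,t]$ with $\I(t')\le CLu/t$. Apply \eqref{vac} at time $t'$ with $m=\lceil u^2\rceil$ and $b=u-9\log u$. Since $v$ is non-increasing,
$$v(t)\le v(t')\le\frac1{u-9\log u}+\frac C{u^2},$$
and \eqref{upper} follows.
\end{proof}

\begin{proof}[Proof of the limit]
By the upper bound, $0\le v(e^r)\le C/r$ for $u_0\le r\le u$. So the integrand on the right of \eqref{balance} is $v(e^r)-1/r+O(r^{-2}\log r)$. The left side is non-negative, and thus
$$\int_{u_0}^u\Big(\frac1r-v(e^r)\Big)\,dr\le C .$$
This inequality and \eqref{upper} pass to any limiting coverage. From now on let $v=1-\rho$. By \eqref{upper} the negative part of the last integrand is integrable, so
\begin{equation}\label{finite}
\int_{u_0}^\infty\Big|\frac1r-v(e^r)\Big|\,dr<\infty .
\end{equation}
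Suppose that $v(e^{r_k})\le(1-\delta)/r_k$ for some $\delta>0$ and some sequence $r_k\to\infty$. By monotonicity, $1/r-v(e^r)\ge\delta/(2r_k)$ on $[r_k,(1+\delta/2)r_k]$. Each of these intervals contributes at least $\delta^2/4$ to \eqref{finite}, which is impossible. Hence $\liminf v(t)\log t\ge1$, and \eqref{upper} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{relaxation}}

\begin{proof}[Proof of the lower bound]
Let $f$ depend on the cars meeting $[a,b]$, and let $\mathcal F_R$ be generated by the cars not contained in $[-R,R]$. For large $R$, Lemma \ref{long} gives
$$\mathbb{E}\Var(f\mid\mathcal F_R)\le\big(1+O(\theta^{-1/4})\big)\frac{\lambda}{2\theta^3}\,\E(f).$$
Given $\mathcal F_R$, let $[x,y]$ be the free part of $[-R,R]$. The cars meeting $[a,b]$ then have density proportional to $\lambda^kc(a'-x)c(y-b')$, where $k$ is their number and $[a',b']$ is their union with $[a,b]$. By Lemma \ref{forget}, this is proportional to $\lambda^ke^{\theta(a'-b')}(1+o(1))$ as $R\to\infty$, uniformly in $x$ and $y$. Hence the variance of $\mathbb{E}(f\mid\mathcal F_R)$ tends to zero, and the bound above holds for $\Var f$. It remains to note that $\theta^3/\lambda=\theta^2e^{-\theta}$.
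\end{proof}

\begin{proof}[Proof of the upper bound]
We count each long gap as an additional car. Let $f_L$ be $N_L$ plus the number of cars with left endpoint in $[0,L]$ that are followed by a long gap. This is a local function. Removing a car with left endpoint in $[0,L]$, other than the first one, lowers $f_L$ by the number of long gaps adjacent to that car. Only two other cars affect $f_L$, each by at most $2$. A gap $g$ is long with probability $e^{-\theta}$, so
$$\lim_{L\to\infty}\frac{\E(f_L)}L=\frac{2e^{-\theta}+2e^{-2\theta}}{1+1/\theta}.$$

We use the renewal-reward theorem \cite{S}. If the cycles of a renewal process have non-lattice length $\xi$ and reward $\zeta$, both square integrable, then the variance of the reward collected in $[0,L]$, divided by $L$, tends to
\begin{equation}\label{smith}
\frac1{\mathbb{E}\xi}\Var\Big(\zeta-\frac{\mathbb{E}\zeta}{\mathbb{E}\xi}\,\xi\Big).
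\end{equation}
For $\xi=1+g$ and $\zeta=1+\mathbf 1_{\{g\ge1\}}$, this equals $(1+O(1/\theta))\theta^{-2}$. Therefore
\begin{equation}\label{test}
\gap(\lambda)\le\lim_{L\to\infty}\frac{\E(f_L)}{\Var f_L}=\big(2+O(1/\theta)\big)\theta^2e^{-\theta}.\qedhere
\end{equation}
\end{proof}

\section{Remaining proofs}\label{remaining}

\subsection{Proof of Proposition \ref{renyi}}

The first car is uniform in the segment, and the two sides are then filled independently in the same way. Record this recursion in a binary tree $T$ with one node per car. The pair $(\omega,T)$ has density $\prod_i\sigma_i^{-1}$, where $1+\sigma_i$ is the length of the vacancy in which car $i$ was placed. There are at most $4^n$ binary trees with $n$ nodes, so the conditional entropy of $T$ given $\omega$ is at most $L\log4$. Hence
$$\int j_0\log j_0\le L\log4+\mathbb{E}\sum_i\log_+(1/\sigma_i).$$
The root contributes nothing to the sum, since $L\ge2$. A car with parameter $\sigma$ leaves two vacancies, each of length uniform on $(0,\sigma)$. They can receive cars only if $\sigma>1$. Given the past of the recursion, the expected contribution of each child is thus at most $\int_0^1\log(1/x)\,dx=1$. So the expected sum is at most $2L$, and $2+\log4<4$. \qed

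\subsection{Proof of Corollary \ref{correlation}}

Let $F$ be $f_L$ centred and normalized in $L^2(\mu)$, and let $T_t$ be the semigroup of the stationary dynamics. The spectral measure of $F$ is supported in $[\gap(\lambda),\infty)$ and has mean $\E(F)$. By Jensen's inequality,
$$e^{-t\E(F)}\le\langle F,T_tF\rangle\le e^{-t\gap(\lambda)} .$$
Let $L\to\infty$ and then $\lambda\to\infty$. By Theorem \ref{relaxation} and \eqref{test}, both $\E(F)$ and $\gap(\lambda)$ are $(1+o(1))\Gamma$. So $\langle F,T_tF\rangle-e^{-\Gamma t}$ tends to zero uniformly in $t$.

By \eqref{smith} with $\zeta=\mathbf 1_{\{g\ge1\}}$, the limit of $\Var(f_L-N_L)/L$ is $O(e^{-\theta})$, while that of $\Var(f_L)/L$ is asymptotic to $\theta^{-2}$. Thus the centred and normalized $N_L$ differs from $F$ by $o(1)$ in $L^2(\mu)$. Since $T_t$ is a contraction, the corollary follows. \qed

\begin{thebibliography}{99}

\bibitem{BKNJN} E. Ben-Naim, J. B. Knight, E. R. Nowak, H. M. Jaeger and S. R. Nagel, Slow relaxation in granular compaction, \emph{Physica D} 123 (1998), 380--385.

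\bibitem{BCC} L. Bertini, N. Cancrini and F. Cesi, The spectral gap for a Glauber-type dynamics in a continuous gas, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002), 91--108.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, \emph{J. Funct. Anal.} 232 (2006), 222--258.

\bibitem{CLL} P. Caputo, C. Labb\'e and H. Lacoin, Mixing time of the adjacent walk on the simplex, \emph{Ann. Probab.} 48 (2020), 2449--2493.

\bibitem{GJ} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009 (2026).

\bibitem{JTT} X. Jin, G. Tarjus and J. Talbot, An adsorption-desorption process on a line: kinetics of the approach to closest packing, \emph{J. Phys. A} 27 (1994), L195--L200.

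\bibitem{KMP} C. Kipnis, C. Marchioro and E. Presutti, Heat flow in an exactly solvable model, \emph{J. Stat. Phys.} 27 (1982), 65--74.

\bibitem{Kn} J. B. Knight, C. G. Fandrich, C. N. Lau, H. M. Jaeger and S. R. Nagel, Density relaxation in a vibrated granular material, \emph{Phys. Rev. E} 51 (1995), 3957--3963.

\bibitem{KNT} A. J. Kolan, E. R. Nowak and A. V. Tkachenko, Glassy behavior of the parking lot model, \emph{Phys. Rev. E} 59 (1999), 3094--3099.

\bibitem{KL} Yu. Kondratiev and E. Lytvynov, Glauber dynamics of continuous particle systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005), 685--702.

\bibitem{KB} P. L. Krapivsky and E. Ben-Naim, Collective properties of adsorption-desorption processes, \emph{J. Chem. Phys.} 100 (1994), 6778--6782.

\bibitem{KVZ} A. Kuchukova, S. S. Vempala and D. J. Zhang, Sampling sphere packings with continuum Glauber dynamics, arXiv:2601.18748 (2026).

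\bibitem{R} A. R\'enyi, On a one-dimensional problem concerning random space filling, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 3 (1958), 109--127.

\bibitem{RC} M. Rodriguez Cartabia, Persistence criteria for a chemostat with variable nutrient input and variable washout with delayed response in growth, arXiv preprint (2022).

\bibitem{S} W. L. Smith, Regenerative stochastic processes, \emph{Proc. Roy. Soc. London Ser. A} 232 (1955), 6--31.

\bibitem{TTV} J. Talbot, G. Tarjus and P. Viot, Adsorption-desorption model and its application to vibrated granular materials, \emph{Phys. Rev. E} 61 (2000), 5429--5438.

\bibitem{Y} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991), 63--80.

\end{thebibliography}

\end{document}
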